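# Growth of Nichols Algebras of Diagonal Type and Cartan Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a braided vector space of diagonal type with connected diagram, over an arbitrary field. We prove that the Nichols algebra $\mathfrak B(V)$ has subexponential growth if and only if its root system is finite or affine. If $V$ is of Cartan type, the growth is polynomial, of order $\exp(\Theta(\sqrt n))$, or exponential, according as the Cartan matrix is finite, affine or indefinite. As a consequence, in any characteristic, $\mathfrak B(V)$ either has a finite root system or grows at least like $\exp(c\sqrt n)$, and this bound is optimal. The proof applies value distribution theory to the Hilbert series and uses no classification of Nichols algebras.

## §1. Introduction

Let $\Bbbk$ be a field of arbitrary characteristic. Let $V$ be a vector space with basis $(x_i)_{i\in I}$, $I=\{1,\dots,\theta\}$, and braiding $x_i\otimes x_j\mapsto q_{ij}\,x_j\otimes x_i$, where $q_{ij}\in\Bbbk^\times$. We study the size of the Nichols algebra $\mathfrak B(V)$, measured by

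$$d(n)=\sum_{k\le n}\dim\mathfrak B^k(V).$$

This function is submultiplicative, so $\lim d(n)^{1/n}$ exists. The growth is *subexponential* if the limit is $1$, and *exponential* otherwise.

The main theorem of Andruskiewitsch and Schneider [AS] concerns braidings of Cartan type in characteristic $0$ whose entries have odd order. It says that $\mathfrak B(V)$ is finite dimensional when the Cartan matrix is of finite type, and gives the converse under further hypotheses. Heckenberger removed these restrictions by means of the Weyl groupoid [H1], and classified the finite root systems [H2]. For positive characteristic see [HW], [LYQW].

Andruskiewitsch, Angiono and Heckenberger conjectured that finite Gelfand–Kirillov dimension already forces the root system to be finite [AAH1]. In characteristic $0$, they proved this in rank 2 and for affine Cartan type [AAH2]. Angiono and García Iglesias then settled Cartan type and rank 3 [AG1], and finally all ranks [AG2]. Their proof, also in characteristic $0$, relies on the list of [H2] and on computer calculations.

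These results separate polynomial growth from all other behaviour. For Kac–Moody algebras there is a finer division into finite, affine and indefinite type [K1]. It does not transfer directly to Nichols algebras at roots of unity, whose imaginary root multiplicities are largely unknown, cf. [HZ]. We establish this division for all braidings of diagonal type.

Let $\alpha_1,\dots,\alpha_\theta$ be the standard basis of $\mathbb Z^\theta$, and let $\chi$ be the bicharacter with $\chi(\alpha_i,\alpha_j)=q_{ij}$. Put

$$q(\alpha)=\chi(\alpha,\alpha),\qquad b(\alpha,\beta)=\chi(\alpha,\beta)\chi(\beta,\alpha).$$

The *diagram* of an ordered basis $X=(\beta_1,\dots,\beta_\theta)$ of $\mathbb Z^\theta$ has vertices labelled $q(\beta_i)$, and an edge labelled $b(\beta_i,\beta_j)$ whenever this scalar is not $1$. We call $V$ *connected* if the diagram of $X_0=(\alpha_1,\dots,\alpha_\theta)$ is connected. With $(n)_q=1+q+\dots+q^{n-1}$, set for $j\ne i$

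$$n_{ij}^X=\inf\{n\ge0:\ (n+1)_{q(\beta_i)}\,(1-q(\beta_i)^n\,b(\beta_i,\beta_j))=0\}.$$

If $n_{ij}^X<\infty$ for all $j\neq i$, the *reflection* $r_iX$ is the basis obtained by replacing $\beta_i$ with $-\beta_i$ and each $\beta_j$ with $\beta_j+n_{ij}^X\beta_i$.

**Definition.** A *chamber* is a basis obtained from $X_0$ by a sequence of reflections. The members of the chambers are the *real roots*; they form a set $R$. We say that $V$ *admits all reflections* if every $r_i$ is defined on every chamber. In that case the root system is called

- *finite*, if $R$ is finite;
- *affine*, if there is a nonzero $\delta\in\mathbb N^\theta$ such that $R+\delta=R$ and $R$ is finite modulo $\mathbb Z\delta$.

In the affine case the interior of the Tits cone is a half-space, in agreement with the terminology of [CMW]; see [Cu] for rank 2. Our main result is the following.

**Theorem 1.1.** *Let $V$ be of diagonal type and connected.*

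1. *If the root system is finite, then $\mathfrak B(V)$ has polynomial growth.*
2. *If the root system is affine, then there are $c,C>0$ and $a<1$ such that $c\sqrt n\le\log d(n)\le Cn^a$ for all $n\geq1$.*
3. *In every other case, including the case where $V$ does not admit all reflections, $\mathfrak B(V)$ has exponential growth.*

Part (1) is well known, and the lower bound in (2) follows an argument of [Ro], [AAH2]. The new statements are (3) and the upper bound in (2).

**Definition.** $V$ is *of Cartan type* if $q_{ii}\ne1$ and $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for $i\neq j$, with integers $-\operatorname{ord}q_{ii}<a_{ij}\le0$. Setting $a_{ii}=2$ gives a generalized Cartan matrix.

For this class, the one studied in [AS], we obtain the exact order of growth. We assume nothing about the orders of the $q_{ij}$, the symmetrizability of the matrix, or the characteristic.

**Theorem 1.2.** *Let $V$ be of Cartan type with indecomposable Cartan matrix $A$.*

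1. *If $A$ is of finite type, then $\mathfrak B(V)$ has polynomial growth.*
2. *If $A$ is affine, then $c\sqrt n\le\log d(n)\le C\sqrt n$ for some $c,C>0$ and all $n\geq1$.*
3. *If $A$ is indefinite, then $\mathfrak B(V)$ has exponential growth.*

The Hilbert series of $\mathfrak B(V)$ is the product of those of the connected components. Hence Theorem 1.1 gives:

**Corollary 1.3.** *Let $V$ be of diagonal type over any field. Either its root system is finite, or $d(n)\ge e^{c\sqrt n}$ for some $c>0$ and all $n\geq1$. In particular, $\operatorname{GKdim}\mathfrak B(V)<\infty$ if and only if the root system is finite.*

By Theorem 1.2, the order $\sqrt n$ is optimal. In characteristic $0$ the last sentence of the Corollary is the theorem of [AG2]; to our knowledge it is new in positive characteristic. One point remains open: for affine root systems that are not of Cartan type, we do not prove that one can take $a=1/2$.

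The proof of Theorem 1.1 (3) rests on a linear relation among translates of the inverse Hilbert series. The relation comes from a Casimir condition, like the one behind Kac's denominator formula [K2]. For the defining relations of Nichols algebras this condition appears in [F], and it is closely related to the description by perverse sheaves in [KS]. If the growth is subexponential, the translates are holomorphic and nonvanishing on the unit polydisc. We then use the Wronskian method of Nevanlinna and H. Cartan [Ca], followed by a Paley-type test with polynomials of the kind used by Cohen, Davenport, and Pigno–Smith [PS]. For the upper bound in (2) we use slope subalgebras, as in [AAH2], [AG1], [N].

The paper is organized as follows. Section 2 collects facts on Hilbert series and reflections. We derive the linear relation in Section 3 and its analytic consequence in Section 4. Parts (3) and (2) of Theorem 1.1 are proved in Sections 5 and 6 respectively. Section 7 treats Cartan type. Our reference for Nichols algebras over arbitrary fields is [HS].

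## §2. Hilbert series and reflections

### 2.1 Multiplicities

We write $B=\mathfrak B(V)$, graded by $\deg x_i=\alpha_i$. Let $h$ be the height, that is, the linear functional with $h(\alpha_i)=1$ for all $i$. Define integers $m(\gamma)$ by

$$H(t)=\sum_\gamma\dim B_\gamma\,t^\gamma=\prod_{\gamma\in\mathbb N^\theta\setminus0}(1-t^\gamma)^{-m(\gamma)}.$$

Put $\Sigma=\{\gamma\in\mathbb N^\theta\setminus 0:m(\gamma)\ne0\}$. We extend $m$ to an even function on $\mathbb Z^\theta$ supported on $\pm\Sigma$. By twisting, $H$ depends only on the diagram.

By Kharchenko's theorem [Kh], $B$ has a basis of ordered monomials in homogeneous generators $y$, with exponents less than certain bounds $h_y\in\{2,3,\dots,\infty\}$. Hence $|m(\gamma)|\le\sum_{k\mid\gamma}\dim B_{\gamma/k}$. If $\gamma$ is indivisible, $m(\gamma)$ is the number of generators of degree $\gamma$. It follows that $B$ has subexponential growth if and only if

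$$|m(\gamma)|=O(e^{\varepsilon\|\gamma\|})\quad\text{for every }\varepsilon>0.\tag{2.1}$$

We also recall from [Ro], [HS, Chapter 15] that

$$m(k\alpha_i+\alpha_j)=1\quad\text{for all integers }0\le k\le n_{ij}^{X_0}.\tag{2.2}$$

**Lemma 2.1.** *Let $V$ be connected, and let $K,K'$ be proper subgroups of $\mathbb Z^\theta$. Then there is $\gamma\in\Sigma\setminus(K\cup K')$ all of whose coordinates are $0$ or $1$.*

*Proof.* Choose vertices $i,j$ with $\alpha_i\notin K$ and $\alpha_j\notin K'$, at minimal distance in the diagram. Let $\gamma$ be the sum of the simple roots along a shortest path from $i$ to $j$. By minimality, $\gamma\equiv\alpha_i \bmod K$ and $\gamma\equiv\alpha_j \bmod K'$. It remains to show that $m(\gamma)=1$.

After twisting, we may assume that $q_{kl}=1$ for distinct non-adjacent $k,l$. Let $S$ be a set of vertices of the path, spanning $e(S)$ edges, and consider the words that use each letter of $S$ once. The entry of the quantum symmetrizer at a pair of such words depends only on the orientations that the two words induce on the edges. All orientations occur. After deleting repeated rows and columns, the matrix is therefore the tensor product over the edges of the invertible matrices $\left(\begin{smallmatrix}1&q_{kl}\\ q_{lk}&1\end{smallmatrix}\right)$.

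So the corresponding component of $B$ has dimension $2^{e(S)}$, which is the number of partitions of $S$ into intervals of the path. The product formula expresses the same dimension as the sum, over all partitions of $S$, of the product of the values of $m$ on the blocks. By induction, $m$ is $1$ on intervals and $0$ on the other nonempty subsets. ∎

### 2.2 Reflections

For a basis $X=(\beta_i)$, let $V_X$ be the braided vector space with matrix $(\chi(\beta_i,\beta_j))$, graded by the $\beta_i$. Let $H_X$ be the Hilbert series of $\mathfrak B(V_X)$. For $J\subseteq I$, let $V_{X,J}$ be the subspace spanned by the basis vectors indexed by $J$. Put

$$N_\beta=\inf\{n\ge1:(n)_{q(\beta)}=0\},\qquad P_\beta=\sum_{0\le n<N_\beta}t^{n\beta}.$$

**Theorem 2.2** ([H1]; [HS, Chapters 13 and 15]). *If $r_iX$ is defined, then $r_ir_iX$ is defined and equals $X$, and*
$$H_X/P_{\beta_i}=H_{r_iX}/P_{-\beta_i}.$$

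Thus the even function $m$ is the same for all chambers. We shall use the following consequences freely.

- In any chamber, each element of $\pm\Sigma$ has all coordinates $\ge0$ or all coordinates $\le0$. Under $r_i$, only the multiples of $\beta_i$ change sign.
- On the line through a real root $\beta$, the function $m$ is $1$ at $\pm\beta$, is $-1$ at $\pm N_\beta\beta$ if $N_\beta<\infty$, and vanishes elsewhere.
- By (2.1), subexponential growth passes from $V$ to $V_{X,J}$, for every chamber $X$ and every $J$.

If $V$ is connected, then so is every $V_X$. Indeed, reflections preserve a decomposition of a diagram into disconnected parts.

The *$J$-residue* of $X$ is the set of chambers obtained from $X$ by the reflections $r_j$, $j\in J$. The $J$-parts of these chambers are the chambers of $V_{X,J}$.

Let $G$ be the set of $g\in GL(\mathbb Z^\theta)$ that preserve $q$ and send some chamber to a chamber. Such a $g$ commutes with the reflections, so $G$ is a group permuting the chambers. Two chambers lie in the same $G$-orbit exactly when they have the same diagram. For $g\in G$ we have $m\circ g=m$, and the set

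$$\operatorname{Inv}(g)=\{\gamma\in\Sigma:g\gamma\in-\Sigma\}$$

is finite.

### 2.3 The Tits cone

Assume that $V$ admits all reflections, and put $R_+=R\cap\mathbb N^\theta$. For a chamber $X$, let $\overline X$ be the set of real linear functionals $\xi$ with $\xi(\beta_i)\ge0$ for all $i$. The *Tits cone* $T$ is the union of the sets $\overline X$.

**Lemma 2.3.**

(a) *A functional $\xi$ lies in $T$ if and only if it is negative on only finitely many elements of $R_+$. In that case, from any chamber one can reach a chamber $X$ with $\xi\in\overline X$ by reflecting only at roots on which $\xi$ is negative. In particular, $T$ is convex.*

(b) *If $\gamma\in\Sigma$ and $\xi(\gamma)<0$ for some $\xi\in T$, then $\gamma$ is a multiple of a real root.*

(c) *If $R$ is finite, then $T$ is the whole space and $H=\prod_{\beta\in R_+}P_\beta$.*

*Proof.* The sets of positive real roots of two chambers differ by finite sets. Reflecting at a root on which $\xi$ is negative lowers by one the number of positive real roots on which $\xi$ is negative. This gives (a).

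In (b), $\gamma$ is negative in a chamber $X$ with $\xi\in\overline X$. So it changes sign at some reflection on the way from $X_0$ to $X$. For (c), apply (a), and then (b) with $\xi=-h$. ∎

Part (c) proves Theorem 1.1 (1).

## §3. A linear relation for the inverse Hilbert series

Put $D=1/H$. For $\gamma=\sum a_i\alpha_i$, let $\varrho(\gamma)=\prod q_{ii}^{a_i}$ and $Q(\gamma)=q(\gamma)/\varrho(\gamma)$.

**Lemma 3.1.** *If $Q(\gamma)\ne1$, then $\operatorname{Tor}^B(\Bbbk,\Bbbk)_\gamma=0$. Hence the coefficient of $t^\gamma$ in $D$ is zero.*

*Proof.* The tensor product of two graded $B$-modules is a $B$-module via

$$x_i(u\otimes v)=x_iu\otimes v+\chi(\alpha_i,\deg u)\,u\otimes x_iv.$$

It is free if the first factor is free, since $B$ is a Hopf algebra. Let $\epsilon:\mathcal P\to\Bbbk$ be a minimal graded free resolution. Then $\mathcal P\otimes\mathcal P$ is again a free resolution of $\Bbbk$. The chain maps $\epsilon_1=\mathrm{id}\otimes\epsilon$ and $\epsilon_2=\epsilon\otimes\mathrm{id}$ both lift the identity of $\Bbbk$. So they induce the same isomorphism

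$$e:H_*(\Bbbk\otimes_B(\mathcal P\otimes\mathcal P))\to\operatorname{Tor}^B(\Bbbk,\Bbbk).$$

On the component of degree $\gamma$ of $\mathcal P\otimes\mathcal P$, define a chain map by

$$\Phi(u\otimes v)=\pm\,\kappa(\deg u)\,v\otimes u,\qquad\kappa(\alpha)=\chi(\alpha,\gamma)/\varrho(\alpha),$$

where $\pm$ is the Koszul sign. Suppose $\deg u=\alpha$, $\deg v=\beta$ and $\gamma=\alpha+\beta+\alpha_i$. Then $\kappa(\alpha+\alpha_i)=\kappa(\alpha)\chi(\alpha_i,\alpha)\chi(\alpha_i,\beta)$, and therefore

$$\Phi(x_i(u\otimes v))=\pm\,\kappa(\alpha)\chi(\alpha_i,\alpha)\;x_i(v\otimes u).$$

As the $x_i$ generate $B$, the map $\Phi$ descends to $\Bbbk\otimes_B(\mathcal P\otimes\mathcal P)$.

Now $\epsilon_1\Phi=\epsilon_2$ and $\epsilon_2\Phi=Q(\gamma)\epsilon_1$. Thus $e=e\Phi=Q(\gamma)e$ in degree $\gamma$, which proves the first claim. The second follows because $D$ is the Euler characteristic of $\operatorname{Tor}^B(\Bbbk,\Bbbk)$. ∎

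For a complex character $\psi$ of $\mathbb Z^\theta$, let $D(\psi t)$ be the series obtained from $D$ by the substitution $t^\gamma\mapsto\psi(\gamma)t^\gamma$.

**Corollary 3.2.** *Let $V$ be connected and $\theta\ge2$. Then there is $N\ge2$ such that the series $D(\psi t)$, where $\psi$ runs over the characters of $\mathbb Z^\theta/N\mathbb Z^\theta$, are linearly dependent over $\mathbb C$.*

*Proof.* Let $i,j$ be adjacent vertices, so that $Q(\alpha_i+\alpha_j)=q_{ij}q_{ji}\ne1$. The group $\Lambda$ generated by all the $q_{kl}$ is finitely generated and abelian. So $q_{ij}q_{ji}\notin\Lambda^N$ for some $N$. Then $Q(\gamma)\ne1$ whenever $\gamma\equiv\alpha_i+\alpha_j \bmod N$. By Lemma 3.1,

$$\sum_\psi\psi(\alpha_i+\alpha_j)^{-1}D(\psi t)=0.\qquad∎$$

## §4. Roots near a hyperplane

The next result is the only analytic input in the proof of Theorem 1.1 (3).

**Proposition 4.1.** *Let $V$ be connected with $\theta\ge2$, and let $N$ be as in Corollary 3.2. Assume that $B$ has subexponential growth. Let $\ell\neq0$ be a real linear functional, and put $\Sigma^-=\{\gamma\in\Sigma:\ell(\gamma)<0\}$. Suppose that $m$ is bounded on $\Sigma^-$ and that, for some $K\geq 1$,*

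$$\#\{\gamma\in\Sigma^-:|\ell(\gamma)|\ge e^{-L}\}\le KL\quad\text{for all }L\ge1.\tag{4.1}$$

*Then there is a nontrivial character $\varphi$ of $\mathbb Z^\theta/N\mathbb Z^\theta$ with the following property. For each $A>0$, only finitely many indivisible $\gamma\in\Sigma$ satisfy*
$$\varphi(\gamma)\ne1\quad\text{and}\quad0<|\ell(\gamma)|\le A.$$

### 4.1 A lemma of Paley type

Let $\mathbb T=\mathbb R^\theta/2\pi\mathbb Z^\theta$, with normalized Haar measure. We regard its points $y$ as functionals on $\mathbb Z^\theta$ with values modulo $2\pi$. For a finite real measure $\mu$ on $\mathbb T$, put $\hat\mu(\gamma)=\int e^{\mathrm iy(\gamma)}d\mu$.

Call an interval *charged* if there is a sequence $\gamma_n$ such that $h(\gamma_n)\to+\infty$, all $\ell(\gamma_n)$ lie in the interval, and $\inf_n|\hat\mu(\gamma_n)|>0$.

**Lemma 4.2.** *If $(0,A]$ is charged, then some compact interval in $(-\infty,0)$ is charged. The same holds with $\ell$ replaced by $-\ell$.*

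*Proof.* Suppose not. Since $\mu$ is real, $\hat\mu(\alpha)\to0$ whenever $h(\alpha)\to-\infty$ while $\ell(\alpha)$ stays in a compact subset of $(0,\infty)$.

Take $\gamma_n$ with $h(\gamma_n)\to+\infty$, $|\hat\mu(\gamma_n)|\ge\eta>0$, $\ell(\gamma_n)>0$ and $\ell(\gamma_n)\to s\ge0$. Fix an integer $M\ge2$, and put $a=1/(2\sqrt M)$ and $a'=\sqrt{1-4a^2}$. Define trigonometric polynomials by $p_0=0$ and

$$p_j=a'p_{j-1}+a\,e_j-a\,\overline{e_j}\,p_{j-1}^2\qquad(1\le j\le M).$$

Here $e_j$ is the unimodular multiple of $e^{\mathrm iy(\gamma_{n_j})}$ with $\int e_j\,d\mu\ge\eta$, and the indices $n_j$ will be chosen successively.

For $|w|=1$ we have $|a'w+a-aw^2|^2\le a'^2+4a^2=1$. By the maximum principle and induction, $|p_j|\le1$.

We arrange that every frequency $\alpha$ of $p_j$ satisfies $\ell(\alpha)>(1-2^{j-M-1})s$. Assume this holds for $j-1$. The new frequencies are $\gamma_{n_j}$ and $\alpha+\alpha'-\gamma_{n_j}$, where $\alpha,\alpha'$ are frequencies of $p_{j-1}$. As $n_j\to\infty$, the latter have height tending to $-\infty$, and their $\ell$-values tend to

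$$\ell(\alpha)+\ell(\alpha')-s>(1-2^{j-M-1})s\ge0.$$

So for large $n_j$ the condition persists, and moreover $|\int\overline{e_j}\,p_{j-1}^2\,d\mu|\le\eta/2$. Hence

$$\operatorname{Re}\int p_j\,d\mu\ge a'\operatorname{Re}\int p_{j-1}\,d\mu+a\eta/2.$$

Since $a'^M\ge1/2$, this gives $\|\mu\|\ge\eta\sqrt M/8$. As $M$ is arbitrary, we have a contradiction. ∎

### 4.2 Proof of Proposition 4.1

By (4.1), $\sum_{\gamma\in\Sigma^-}|\ell(\gamma)|<\infty$.

**Step 1. Wronskians.** Let $U$ be the open convex set of functionals $\xi'+s\ell$, where $s\ge0$ and $\xi'(\alpha_i)>0$ for all $i$. For $z=\xi+\mathrm iy$ with $\xi\in U$, put $t^\gamma=e^{-z(\gamma)}$. Let $\partial$ be the derivative in the direction $\ell$.

The functional $\ell$ is bounded below on $\Sigma$. So, by (2.1), the products

$$F_\psi=\prod_{\gamma\in\Sigma,\ \ell(\gamma)\ne0}(1-\psi(\gamma)t^\gamma)^{m(\gamma)}$$

define meromorphic functions on $U+\mathrm i\mathbb R^\theta$, periodic in $y$. Their zeros and poles come only from the factors with $\gamma\in\Sigma^-$.

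On the unit polydisc, $D(\psi t)/F_\psi$ is a nonvanishing function killed by $\partial$. By Corollary 3.2, the Wronskian of the $F_\psi$ with respect to $\partial$ is identically zero. Choose a minimal set $\psi_0,\dots,\psi_r$ with this property; then $r\ge1$. Put

$$f_j=F_{\psi_j}/F_{\psi_0},\qquad W_j=\operatorname{Wr}(f_i:i\ne j)\not\equiv0,\qquad L_j=W_j\Big/\prod_{i\ne j}f_i.$$

The functions $a_j=(-1)^jW_j/W_0$ satisfy $\sum_ja_j\partial^kf_j=0$ for $0\le k\le r$. Differentiating, we get $\sum_{j\ge1}(\partial a_j)\partial^kf_j=0$ for $k<r$. As $W_0\not\equiv0$, it follows that $\partial a_j=0$. Since $f_0=1$, we also have

$$\log|f_j|=\log|L_j|-\log|L_0|-\log|a_j|.\tag{4.2}$$

Note that $L_j$ is a fixed polynomial in the logarithmic derivatives $\partial^k\log f_i$, $1\le k<r$.

**Step 2. A lower bound.** Let $\Pi=\prod_{\gamma\in\Sigma^-}(1-t^{N\gamma})$. Each $\Pi^k\partial^k\log f_i$ is holomorphic, hence so is $\Pi^{r^2}L_j$.

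For a nonzero holomorphic function $F$ that is periodic in $y$, the mean $\int_{\mathbb T}\log|F(\xi+\mathrm iy)|\,dy$ is a finite convex function of $\xi\in U$ [Rn]. It is therefore bounded below on bounded sets. At $\xi=s\ell+\varepsilon h$, Jensen's formula gives

$$\int_{\mathbb T}\log|\Pi|\,dy=N\sum_{\gamma\in\Sigma^-}\max(0,-\xi(\gamma))\le Ns\sum_{\gamma\in\Sigma^-}|\ell(\gamma)|.$$

So there is a constant $C$ such that

$$\int_{\mathbb T}\log|L_j(s\ell+\varepsilon h+\mathrm iy)|\,dy\ge-C\qquad(1\le s\le2,\ 0<\varepsilon\le1).\tag{4.3}$$

From now on, all constants are independent of $\varepsilon$.

**Step 3. Avoiding zeros and poles.** The functional $\xi=s\ell+\varepsilon h$ vanishes at $\gamma\in\Sigma$ exactly when $\gamma\in\Sigma^-$ and $s/\varepsilon=h(\gamma)/|\ell(\gamma)|$. By (4.1), at most $KL$ of these ratios are $\le e^L$.

Hence there are $s_1\in(1,2]$ and a sequence $\varepsilon\to0$ for which $[1/\varepsilon,s_1/\varepsilon]$ contains no such ratio. We only use these values of $\varepsilon$, and $s\in[1,s_1]$. Then $f_j$ has no zeros or poles over $\xi$.

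Put $u_j(s,y)=\log|f_j(\xi+\mathrm iy)|$ and $\nu(\gamma)=\sum_{k\mid\gamma}m(\gamma/k)/k$. We expand each factor of $f_j$, using $|1-w|=|w|\,|1-w^{-1}|$ when $\xi(\gamma)<0$. The factors $|w|$ cancel between numerator and denominator, and we obtain

$$u_j(s,y)=-\sum_{\gamma\in\mathbb N^\theta,\ \ell(\gamma)\ne0}\nu(\gamma)\,e^{-|\xi(\gamma)|}\operatorname{Re}\!\big[(\psi_j(\gamma)-\psi_0(\gamma))\,e^{-\mathrm iy(\gamma)}\big].\tag{4.4}$$

Let $\mathsf E$ be the operator of averaging over the closure of $\mathbb R\ell$ in $\mathbb T$. It kills $u_j$ by (4.4), and it fixes $\log|a_j|$ because $\partial a_j=0$. So (4.2) gives

$$u_j=(1-\mathsf E)(\log|L_j|-\log|L_0|).$$

Put $\Psi(s)=\max_j\|u_j(s,\cdot)\|_{L^1(\mathbb T)}$. Using (4.3), we conclude that

$$\Psi(s)\le C\Big(1+\max_j\int_{\mathbb T}\log^+|L_j|\,dy\Big).\tag{4.5}$$

**Step 4. A uniform bound.** Suppose that $[s-\eta,s+\eta]\subseteq[1,s_1]$. For fixed $y$, the function $\sigma\mapsto\log f_j(\sigma\ell+\varepsilon h+\mathrm iy)$ has a holomorphic branch on the disc $|\sigma-s|\le\eta$.

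Its $k$-th derivative at the centre is bounded by $2\,k!\,\eta^{-k}$ times the mean, over the boundary circle, of the absolute value of its real part. Integrating over $y$ gives

$$\|\partial^k\log f_j\|_{L^1(\mathbb T)}\le2\,k!\,\eta^{-k}\max_{|s'-s|\le\eta}\Psi(s').$$

Since $\int\log^+|v|\le\log(1+\|v\|_1)$, inequality (4.5) yields

$$\Psi(s)\le C\Big(1+\log^+\tfrac1\eta+\log^+\max_{|s'-s|\le\eta}\Psi(s')\Big).$$

Let $M$ be the maximum on $[1,s_1]$ of $\min(s-1,s_1-s)\,\Psi(s)$. If $M>0$, apply the last inequality at a point where $M$ is attained, with $\eta=\frac12\min(s-1,s_1-s)$. There $\Psi(s')\le M/\eta$ for $|s'-s|\le\eta$, so

$$M\le2C\eta\,\big(1+2\log^+\tfrac1\eta+\log^+M\big)\le C'(1+\log^+M).$$

Thus $M$ is bounded independently of $\varepsilon$. The same holds for $\Psi(s_*)$, where $s_*=(1+s_1)/2$.

**Step 5. Conclusion.** Let $\mu$ be a weak limit point of the measures $u_1(s_*,y)\,dy$ as $\varepsilon\to0$, and put $\varphi=\psi_1/\psi_0\neq1$. By (4.4), $\hat\mu$ vanishes outside $\pm\mathbb N^\theta$, and

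$$|\hat\mu(\gamma)|=\tfrac12\,|\nu(\gamma)|\,|\varphi(\gamma)-1|\,e^{-s_*|\ell(\gamma)|}\qquad(\gamma\in\mathbb N^\theta,\ \ell(\gamma)\ne0).\tag{4.6}$$

We claim that no compact interval in $(-\infty,0)$ is charged. For $\gamma\in\mathbb N^\theta$ with $\ell(\gamma)$ in such an interval,

$$|\nu(\gamma)\,\ell(\gamma)|\le\sum_{\beta\in\Sigma^-,\ \gamma\in\mathbb N\beta}|m(\beta)\,\ell(\beta)|.$$

Each $\beta$ occurs here for only finitely many such $\gamma$, and $\sum_{\Sigma^-}|m(\beta)\ell(\beta)|<\infty$. Hence $\nu(\gamma)\to0$ as $h(\gamma)\to\infty$, which proves the claim.

By Lemma 4.2, no interval $(0,A]$ is charged. By the same Lemma for $-\ell$, no interval $[-A,0)$ is charged either. For indivisible $\gamma\in\Sigma$, the number $\nu(\gamma)=m(\gamma)$ is a nonzero integer. The Proposition now follows from (4.6). ∎

## §5. Proof of Theorem 1.1 (3)

### 5.1 Outline

Throughout this section, $V$ is connected and $B$ has subexponential growth. We must show that the root system is finite or affine. This is clear for $\theta=1$, so we assume $\theta\ge2$.

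We apply Proposition 4.1 three times. The first application shows that all reflections exist. The second shows that every element of $G$ has spectral radius $1$, and this implies that only finitely many diagrams occur. A geometric argument then shows that a minimal infinite subsystem is affine. The third application shows that no vertex can be attached to such a subsystem.

### 5.2 Reflections and symmetries

**Lemma 5.1.** *$V$ admits all reflections.*

*Proof.* Suppose that $n_{ij}^X=\infty$ for some chamber $X$. Replacing $V$ by $V_{X,\{i,j\}}$, we may assume that $\theta=2$ and $n_{12}^{X_0}=\infty$.

Let $\ell$ be the coefficient of $\alpha_2$, so that $\Sigma^-=\emptyset$. By (2.2), the indivisible vectors $k\alpha_1+\alpha_2$, $k\ge0$, all lie in $\Sigma$, and $\ell=1$ on them. A nontrivial character differs from $1$ on infinitely many of them. This contradicts Proposition 4.1. ∎

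**Lemma 5.2.** *Every $g\in G$ has spectral radius $1$.*

*Proof.* Suppose that $g$ has spectral radius $\lambda>1$. Replacing $g$ by a power, we may assume $g\equiv1 \bmod N$. For $\tau>\lambda$, put

$$\ell_\tau=\sum_{k\ge0}\tau^{-k}\,h\circ g^k,\qquad\text{so that}\quad\ell_\tau\circ g=\tau(\ell_\tau-h).$$

Since $\|g^k\|\ge\lambda^k$, there is $i$ with $\sum_k\lambda^{-k}\|g^k\alpha_i\|=\infty$. The roots $g^k\alpha_i$ are then distinct. As $\operatorname{Inv}(g)$ is finite, they eventually have constant sign. So $|\ell_\tau(\alpha_i)|\to\infty$ as $\tau\downarrow\lambda$.

Let $\ell$ be a limit point of $\ell_\tau/\|\ell_\tau\|$. Then $\ell\ne0$ and $\ell\circ g=\lambda\ell$. Moreover, $\ell(\gamma)\ge0$ whenever $g^k\gamma\in\mathbb N^\theta$ for all $k\ge0$.

Hence each $\gamma\in\Sigma^-$ has the form $g^{-k}\beta$ with $k\ge0$ and $\beta\in\operatorname{Inv}(g)$. For such $\gamma$ we have $m(\gamma)=m(\beta)$ and $\ell(\gamma)=\lambda^{-k}\ell(\beta)$. So Proposition 4.1 applies and provides a character $\varphi$.

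By Lemma 2.1, there is an indivisible $\gamma\in\Sigma$ with $\varphi(\gamma)\ne1$ and $\ell(\gamma)\ne0$. For $k\geq0$, choose the sign so that $\gamma_k=\pm g^{-k}\gamma$ lies in $\Sigma$. These vectors are indivisible and satisfy $\varphi(\gamma_k)\ne1$ and $|\ell(\gamma_k)|=\lambda^{-k}|\ell(\gamma)|$. This contradicts Proposition 4.1. ∎

**Lemma 5.3.** *The chambers have only finitely many diagrams. Equivalently, they form finitely many $G$-orbits.*

*Proof.* Let $\Lambda$ be the group generated by the $q_{ij}$. Write $(\alpha,\beta)$ for the image of $b(\alpha,\beta)$ in $\Lambda\otimes\mathbb Q$, in additive notation. The torsion subgroup of $\Lambda$ is finite. So it suffices to show that the Gram matrices of the chambers take finitely many values.

Call a real root $\beta$ *generic* if $(\beta,\beta)\ne0$, that is, if $q(\beta)$ has infinite order. Suppose that $\beta=\beta_i$ is generic and belongs to the chamber $X$. Since all $n_{ij}^X$ are finite, there is a linear map $\beta^\vee:\mathbb Z^\theta\to\mathbb Z$ with $b(\beta,\alpha)=q(\beta)^{\beta^\vee(\alpha)}$. The reflection $s_\beta(\alpha)=\alpha-\beta^\vee(\alpha)\beta$ preserves $q$ and sends $X$ to $r_iX$. So $s_\beta\in G$.

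Let $\beta,\gamma$ be generic and not proportional, with $(\beta,\gamma)\ne0$. On the plane they span, $s_\beta s_\gamma$ has determinant $1$ and trace $\beta^\vee(\gamma)\gamma^\vee(\beta)-2$. By Lemma 5.2, $1\le\beta^\vee(\gamma)\gamma^\vee(\beta)\le4$. Also

$$2(\beta,\gamma)=\beta^\vee(\gamma)(\beta,\beta)=\gamma^\vee(\beta)(\gamma,\gamma).$$

Pairwise orthogonal generic roots are linearly independent. Comparing with a maximal set of them, we see that $(\beta,\beta)$ takes finitely many values on $R$. So does $(\beta,\gamma)$ on pairs of generic roots.

Finally, let $\beta_i,\beta_j$ belong to a chamber $X$, with $\beta_i$ not generic and $(\beta_i,\beta_j)\ne0$. Then $n=n_{ij}^X=N_{\beta_i}-1\ge1$, and $n$ takes finitely many values. The real root $\beta_j+n\beta_i$ has square length $(\beta_j,\beta_j)+2n(\beta_i,\beta_j)$. Hence $(\beta_i,\beta_j)$ also takes finitely many values. ∎

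Let $G_0=\{g\in G:g\equiv1 \bmod 3\}$, a subgroup of finite index. Let $\zeta$ be an eigenvalue of an element of $G_0$. By Lemma 5.2, $(\zeta-1)/3$ is an algebraic integer whose conjugates all have modulus at most $2/3$, so $\zeta=1$. Thus $G_0$ is unipotent, and it is nilpotent by Kolchin's theorem.

### 5.3 Minimal infinite root systems

**Lemma 5.4.** *Assume that $R$ is infinite, and that $V_{X,J}$ has a finite root system for every chamber $X$ and every $J\subsetneq I$. Then the root system of $V$ is affine. The vector $\delta$ is fixed by $G_0$ and has positive coordinates in every chamber.*

*Proof.* We first show that $T\setminus\{0\}$ is open. Let $0\ne\xi\in\overline X$, and put $J=\{j:\xi(\beta_j)=0\}\subsetneq I$. For every $Y$ in the $J$-residue of $X$, we have $\xi\in\overline Y$, and $\xi$ is positive on the roots of $Y$ with index outside $J$. By Lemma 2.3 (c) for $V_{X,J}$, finitely many of these sets $\overline Y$ cover a neighbourhood of $\xi$.

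Moreover, a real root $\beta$ with $\xi(\beta)=0$ lies in the span of the $\beta_j$, $j\in J$. It changes sign within the residue, again because $V_{X,J}$ has a finite root system. Hence:

$$\text{if }0\neq\xi\in T\text{ vanishes at }\beta\in R,\text{ then }\xi\in\overline Y\text{ for a chamber }Y\text{ containing }\beta.\tag{5.1}$$

Next we construct $\delta$. The convex cone $T$ does not contain $-h$, so its dual cone is nonzero. Among the nonzero closed $G_0$-stable subcones of the dual cone, choose one, $K$, whose span has least dimension.

Suppose that $G_0$ acts nontrivially on this span. Then its image contains a central element $g\ne1$. Take $v\in K$ with $gv\ne v$. The rays through $g^kv$ converge to a $g$-fixed ray of $K$. So $K\cap\ker(g-1)$ is a nonzero closed stable cone with smaller span, a contradiction.

Hence $G_0$ fixes a real vector $\delta\ne0$ with $\xi(\delta)\ge0$ on $T$. As $T\setminus\{0\}$ is open, $\xi(\delta)>0$ there. So $\delta$ has positive coordinates in every chamber. Put $E=\{\xi:\xi(\delta)=1\}$; then each $\overline X\cap E$ is compact.

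Fix $\beta\in R$, and let $S$ be its stabilizer in $G_0$. By Lemma 5.3, the chambers containing $\beta$ form finitely many $S$-orbits. By (5.1), the set $T\cap E\cap\beta^\perp$ is therefore the union of the $S$-translates of a compact set. It is also a nonempty open subset of the affine space $E\cap\beta^\perp$.

If a vector $\gamma$ is fixed by $S$, the function $\xi\mapsto\xi(\gamma)$ attains a maximum on this open set, so it is constant on $E\cap\beta^\perp$. Thus

$$\text{every }S\text{-fixed vector lies in }\mathbb R\beta+\mathbb R\delta.\tag{5.2}$$

The same argument on $T\cap E$ shows that every $G_0$-fixed vector lies in $\mathbb R\delta$. Since $\theta\ge2$, we have $\beta\notin\mathbb R\delta$, and so $S\ne G_0$.

As $G_0$ is nilpotent, some $g\in G_0\setminus S$ normalizes $S$. Then $g\beta$ is fixed by $S$. By (5.2) and unipotence, $g\beta=\beta+c\delta$ with $c\ne0$. In particular $c\delta\in\mathbb Z^\theta$, and $\beta+\mathbb Zc\delta\subseteq R$.

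There are finitely many $G_0$-orbits in $R$, and $G_0$ fixes $\delta$. So after rescaling $\delta$ we have $\delta\in\mathbb N^\theta$ and $R+\delta=R$. Each class modulo $\mathbb Z\delta$ contains a root $\beta$ with $|h(\beta)|\le h(\delta)$. There are finitely many such roots, because $R\subseteq\pm\mathbb N^\theta$. ∎

### 5.4 End of the proof

Suppose that $R$ is infinite. Choose a chamber $X$ and a subset $J\subseteq I$ such that $V_{X,J}$ has an infinite root system, with $|J|$ minimal. Then $|J|\ge2$ and $V_{X,J}$ is connected. By Lemma 5.4 it is affine, with some vector $\delta$. It remains to show that $J=I$.

Suppose not. Then some vertex $i\notin J$ is adjacent in $X$ to a vertex $j\in J$. Replacing $V$ by $V_{X,J\cup\{i\}}$, we may assume that $X=X_0$ and $I=J\cup\{i\}$. Let $\ell$ be the coefficient of $\alpha_i$, and let $\mathcal R$ be the $J$-residue of $X_0$.

Let $G'$ be the group of those $g\in G$ that preserve $\mathcal R$ and satisfy $g\equiv1 \bmod 3N$. It preserves $\ell$ and fixes $\delta$. By Lemma 5.3, it has finitely many orbits on $\mathcal R$.

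Since $\Sigma^-=\emptyset$, Proposition 4.1 provides a character $\varphi$. By Lemma 2.1, there is $\gamma\in\Sigma$ with $\ell(\gamma)=1$ and $\varphi(\gamma)\ne1$. Every element of $G'\gamma$ has the same properties, so this orbit is finite. Thus the stabilizer $G''$ of $\gamma$ in $G'$ still has finitely many orbits on $\mathcal R$.

For $Y=(\beta_k^Y)\in\mathcal R$, put $\gamma_Y=\beta_i^Y-\gamma\in\mathbb Z^J$. Let $E$ be the affine space of functionals $\xi$ on $\mathbb R^J$ with $\xi(\delta)=1$. By Lemma 2.3 (a), $E$ lies in the Tits cone of $V_{X_0,J}$.

The part of $E$ in the closed chamber of $V_{X_0,J}$ defined by $Y$ is compact, and $\gamma_{gY}=g\gamma_Y$ for $g\in G''$. So there is a constant $C$ such that $\xi(\gamma_Y)\ge-C$ whenever $\xi\in E$ lies in this closed chamber.

Now let $\xi\in E$ and $Y\in\mathcal R$ be arbitrary. For $k\in J$,

$$\gamma_{r_kY}=\gamma_Y+n_{ki}^Y\beta_k^Y.$$

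So reflecting at a root on which $\xi$ is negative does not increase $\xi(\gamma_Y)$. By Lemma 2.3 (a), we get $\xi(\gamma_Y)\ge-C$ on all of $E$.

An affine function that is bounded below on $E$ is constant. Hence $\gamma_Y\in\mathbb R\delta$ for every $Y\in\mathcal R$. But $\gamma_{r_jX_0}-\gamma_{X_0}=n_{ji}^{X_0}\alpha_j$, with $n_{ji}^{X_0}\ge1$ and $\alpha_j\notin\mathbb R\delta$. This contradiction proves Theorem 1.1 (3). ∎

## §6. Affine root systems

In this section the root system is affine, and we prove Theorem 1.1 (2).

Let $\beta\in R_+$. The real roots $\beta+k\delta$, $k\ge0$, are indivisible and have multiplicity $1$, so each is the degree of a PBW generator. The ordered products of the subsets of the first $K$ of these generators are linearly independent and have height $O(K^2)$. This gives $\log d(n)\ge c\sqrt n$.

For the upper bound we must control the imaginary roots. No real root lies on $\mathbb R\delta$, since real roots are indivisible and $R+\delta=R$. By Lemma 2.3 (a), $T$ contains every $\xi$ with $\xi(\delta)>0$. By Lemma 2.3 (b), each element of $\Sigma\setminus\mathbb R\delta$ is therefore a multiple of a real root.

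Choose a real functional $\omega$ with $\omega(\delta)=0$ that vanishes on no real root. It takes finitely many values on $R$. We call $\omega(\deg u)$ the *level* of a homogeneous element $u\in B$.

### 6.1 Slope subalgebras

For $u\in B_\gamma$, let $\Delta_\alpha(u)$ be the component of $\Delta(u)$ in $B_\alpha\otimes B_{\gamma-\alpha}$. Given a translation-invariant total order $\prec$ on $\mathbb Z^\theta$, put

$$B_\gamma^{\succeq\alpha}=\{u\in B_\gamma:\Delta_{\alpha'}(u)=0\text{ for all }\alpha'\prec\alpha\}.$$

Since $\Delta$ is multiplicative, $\mathcal E=\bigoplus_\gamma B_\gamma^{\succeq0}$ and $\mathcal F=\bigoplus_\gamma B_\gamma^{\succeq\gamma}$ are subalgebras.

**Lemma 6.1.** *Multiplication, in either order, gives an isomorphism*
$$\bigoplus_{\alpha'\succeq\alpha}\mathcal F_{\alpha'}\otimes\mathcal E_{\gamma-\alpha'}\to B_\gamma^{\succeq\alpha}.$$
*If $u\in\mathcal E_\beta$ and $v\in\mathcal F_\alpha$, then*
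$$uv-\chi(\beta,\alpha)\,vu\in\sum_{\alpha'\succ\alpha}\mathcal F_{\alpha'}\mathcal E=\sum_{\alpha'\succ\alpha}\mathcal E\,\mathcal F_{\alpha'}.$$

*Proof.* Both $uv$ and $vu$ lie in $B_{\alpha+\beta}^{\succeq\alpha}$. Moreover, $\Delta_\alpha(vu)=v\otimes u$ and $\Delta_\alpha(uv)=\chi(\beta,\alpha)\,v\otimes u$.

Conversely, let $w\in B_\gamma^{\succeq\alpha}$. We claim that $\Delta_\alpha(w)\in\mathcal F_\alpha\otimes\mathcal E_{\gamma-\alpha}$. Indeed, if either tensor factor failed its condition, coassociativity would give $\Delta_{\alpha'}(w)\ne0$ for some $\alpha'\prec\alpha$.

Only finitely many $\alpha'$ occur for a given $\gamma$. All the claims now follow by descending induction on $\alpha$. ∎

We apply the Lemma to two lexicographic orders.

- Compare first by $\omega$ and then by $h$, breaking ties by any fixed order. Write $A^{\ge}=\mathcal E$ and $A^{<}=\mathcal F$.
- Compare first by $\omega$ and then by $-h$, breaking ties in the same way. Write $A^{>}=\mathcal E$ and $A^{\le}=\mathcal F$.

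Thus $A^{\ge}$ is defined by requiring that all left tensor factors of the coproduct have level $\ge0$. For $A^{>}$, all non-scalar left factors must have level $>0$. The algebras $A^{\le}$ and $A^{<}$ are described in the same way by the right factors.

The algebras $A^{\ge}$ and $A^{\le}$ have the same level zero part, which we call $Z$. Lemma 6.1 gives tensor decompositions

$$B=A^{<}A^{\ge},\qquad A^{\ge}=ZA^{>}=A^{>}Z,\qquad A^{\le}=A^{<}Z=ZA^{<}.$$

Hence $H=H_{A^<}H_ZH_{A^>}$. The nonconstant terms of these three factors have negative, zero and positive level respectively. By uniqueness of the product expansion,

$$H_{A^>}=\prod_{\beta\in R_+,\ \omega(\beta)>0}P_\beta,\qquad H_{A^<}=\prod_{\beta\in R_+,\ \omega(\beta)<0}P_\beta,\tag{6.1}$$

and all degrees of $Z$ lie on $\mathbb R\delta$.

Write $Z^j$ for the component of $Z$ of height $j$. Write $A_s$ for the level $s$ part of $A^>$ if $s>0$, and of $A^<$ if $s<0$. The second statement of Lemma 6.1 gives

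$$zu\in\Bbbk\,uz+\sum_{j'<j}A_sZ^{j'}\qquad(z\in Z^j,\ u\in A_s\text{ homogeneous}).\tag{6.2}$$

### 6.2 The imaginary part

Let a subscript $+$ denote the augmentation ideal. We have

$$B=Z\oplus(A^<_+B+BA^>_+).$$

Comparing levels shows that $ZA^<_+=A^<_+Z$ and $ZA^>_+=A^>_+Z$. So the projection $\operatorname{pr}:B\to Z$ is a graded map of $Z$-bimodules. Put $L=\max_i|\omega(\alpha_i)|$ and

$$\mathcal C=\sum_{0<s\le L}\operatorname{pr}(A_sA_{-s})\subseteq Z_+.$$

Choose a basis of $\mathcal C$ consisting of elements $\operatorname{pr}(uv)$ with $u\in A_s$ and $v\in A_{-s}$ homogeneous. Order it totally, so that elements of greater height are greater.

**Lemma 6.2.** *The non-increasing words in this basis span $Z$.*

*Proof.* Each $x_i$ lies in $A^>$ or in $A^<$, according to the sign of $\omega(\alpha_i)$. Hence

$$Z_+=\sum_i\operatorname{pr}(x_iB)=\sum_{\omega(\alpha_i)>0}\operatorname{pr}(x_iA^<)\,Z\subseteq\mathcal CZ.$$

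So $\mathcal C$ generates the algebra $Z$.

Let $c'=\operatorname{pr}(uv)$ be a basis element, and let $z\in Z^j$. Applying (6.2) twice, we get

$$zc'=\operatorname{pr}(zuv)\in\Bbbk\,c'z+\sum_{j'<j}\mathcal C\,Z^{j'}.$$

By homogeneity, the factors from $\mathcal C$ in the last sum have greater height than $c'$.

Take for $z$ a basis element $c<c'$. Then $cc'$ is a combination of words whose first letter is greater than $c$. So any word that is not non-increasing is a combination of lexicographically greater words of the same height. There are finitely many words of each height, and the Lemma follows. ∎

There are $O(n)$ positive real roots of height at most $n$, and $|\omega|$ is bounded below on $R$ by a positive constant. So a monomial of (6.1) whose level is at most $L$ in absolute value involves a bounded number of roots. Consequently, the dimension of the height $n$ part of $\mathcal C$ is bounded by a polynomial in $n$.

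By Lemma 6.2 and (6.1), there is $K\ge1$ such that

$$\log H(e^{-\varepsilon},\dots,e^{-\varepsilon})=O(\varepsilon^{-K})\qquad(\varepsilon\to0).$$

We have $d(n)\le e^{n\varepsilon}H(e^{-\varepsilon},\dots,e^{-\varepsilon})$. Taking $\varepsilon=n^{-1/(K+1)}$ gives

$$\log d(n)=O\big(n^{K/(K+1)}\big).\tag{6.3}$$

This completes the proof of Theorem 1.1. ∎

## §7. Braidings of Cartan type

*Proof of Theorem 1.2.* For a braiding of Cartan type, $n_{ij}^{X_0}=-a_{ij}$, and the simple reflections $s_i(\alpha_j)=\alpha_j-a_{ij}\alpha_i$ preserve $q$. So $V$ admits all reflections, the chambers are the translates of $X_0$ under the Weyl group $W$ of $A$, and $R$ is the set of real roots of the Kac–Moody algebra $\mathfrak g(A)$.

The set $R$ is finite exactly when $A$ is of finite type [K2, Proposition 4.9]. If $A$ is affine, then so is the root system [K2, Proposition 6.3].

Conversely, suppose that the root system is affine. The line $\mathbb R\delta$ is the asymptotic direction of $R$, so it is $W$-stable. It contains no $\alpha_i$, so $s_i\delta=\delta$ for all $i$. This means $A\delta=0$, and hence $A$ is affine [K2, Theorem 4.3].

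In view of Theorem 1.1, only the upper bound in (2) remains to be proved. An affine matrix is symmetrizable. Let $(\alpha_i|\alpha_j)=d_ia_{ij}$ be a symmetrization with positive integers $d_i$, and let $\rho$ be a Weyl vector.

Let $V'$ be the braided vector space over the rational function field $\Bbbk(\zeta)$ with matrix $q_{ij}\zeta^{d_ia_{ij}}$. It is of Cartan type with the same matrix $A$, and all its $N_\beta$ are infinite. The ranks of the quantum symmetrizers can only drop at $\zeta=1$. Hence

$$\dim\mathfrak B(V)_\gamma\le\dim\mathfrak B(V')_\gamma\quad\text{for all }\gamma.$$

Write $\sum e_\gamma t^\gamma$ for the inverse Hilbert series of $\mathfrak B(V')$. By Theorem 2.2, $e_{\rho-w(\rho-\gamma)}=\det(w)\,e_\gamma$ for $w\in W$. By Lemma 3.1, $e_\gamma\ne0$ implies $(\gamma|\gamma)=2(\rho|\gamma)$.

We now argue as in [K2, §10.4]. Let $e_\gamma\ne0$, with $\gamma$ of least height in its orbit under this shifted action. Then $(\rho-\gamma|\alpha_i)\ge0$ for all $i$. The equality $(\rho|\gamma)+(\rho-\gamma|\gamma)=0$ then forces $\gamma=0$. So

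$$\sum_\gamma e_\gamma t^\gamma=\sum_{w\in W}\det(w)\,t^{\rho-w\rho}.$$

By the denominator formula, the multiplicities of $V'$ are the root multiplicities of $\mathfrak g(A)$. These are bounded, and there are $O(n)$ roots of height at most $n$ [K2, Chapters 6–8]. So the computation leading to (6.3) holds with $K=1$, and $\log d(n)=O(\sqrt n)$. ∎

**Question.** Is $\log d(n)=O(\sqrt n)$ for every Nichols algebra of diagonal type with affine root system? This would follow if the multiplicities on the line $\mathbb R\delta$ were bounded.
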